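\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\DeclareMathOperator{\odd}{odd}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1: #2.}}

\title{Cycle decompositions of graphs of polylogarithmic minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is \emph{Eulerian} if all its degrees are even. A conjecture of Haj\'os from 1968 states that the edges of an Eulerian graph on $n$ vertices can be partitioned into at most $\frac{n-1}{2}$ cycles. We show that $\frac n2+o(n)$ cycles suffice whenever the minimum degree is at least polylogarithmic in $n$. This was previously known for linear minimum degree. Under the same condition, we obtain the asymptotically optimal constant $\frac32$ in the Erd\H{o}s--Gallai problem on decompositions into cycles and edges. We also show that Gallai's path decomposition conjecture holds asymptotically as soon as the minimum degree tends to infinity.
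\end{abstract}

\maketitle

\section{Introduction}

How few cycles are needed to partition the edges of a graph? Such a partition exists precisely when all degrees are even, and we call such graphs \emph{Eulerian} (whether or not they are connected). The most economical partitions consist of Hamilton cycles. The first example is Walecki's decomposition of a complete graph of odd order $n$ into $\frac{n-1}{2}$ Hamilton cycles, found in the 19\textsuperscript{th} century. In 2013, K\"uhn and Osthus \cite{KO} obtained Hamilton decompositions of large dense regular robust outexpanders. Their work led to the solution, for large $n$, of the Hamilton decomposition conjecture by Csaba, K\"uhn, Lo, Osthus, and Treglown \cite{CKLOT}, and of Jackson's conjecture on bipartite tournaments by Granet \cite{Granet}.

These results concern dense, regular, and well connected host graphs. In this paper, we ask how much of the count in Walecki's theorem survives for graphs which may be sparse, irregular, and poorly connected.

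\subsection{Haj\'os' conjecture}

In 1968, Haj\'os (see \cite{Lovasz}) predicted that complete graphs are the worst case.

\begin{conjecture}[Haj\'os]\label{conj:Hajos}
Any Eulerian graph on $n$ vertices can be decomposed into at most $\lfloor\frac{n-1}{2}\rfloor$ cycles.
\end{conjecture}

Even the order of magnitude was settled only recently. In the 1960s, Erd\H{o}s and Gallai (see \cite{Erdos}) conjectured that any graph on $n$ vertices decomposes into $O(n)$ cycles and edges, and observed that $O(n\log n)$ suffice. This was improved to $O(n\log\log n)$ by Conlon, Fox, and Sudakov \cite{CFS} in 2014, and to $O(n\log^* n)$ by Buci\'c and Montgomery \cite{BM} in 2024. Proofs of the linear bound appeared in 2026 in \cite{OpenAI} and in work of Kim \cite{Kim}. They confirm Conjecture~\ref{conj:Hajos} up to a constant factor. For dense graphs, the correct constants were determined by Gir\~ao, Granet, K\"uhn, and Osthus \cite{GGKO}.

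\begin{thm}[\cite{GGKO}]\label{thm:GGKO}
For any $\alpha,\eps>0$, there exists $n_0$ such that any graph $G$ on $n\geq n_0$ vertices with $\delta(G)\geq\alpha n$ can be decomposed into at most $\frac n2+\eps n$ paths, into at most $\frac{3n}2+\eps n$ cycles and edges, and, if $G$ is Eulerian, into at most $\frac n2+\eps n$ cycles.
\end{thm}

Its proof relies on Szemer\'edi's regularity lemma. We show that polylogarithmic minimum degree is enough.

\begin{thm}\label{thm:Hajos}
There exists $C>0$ such that any Eulerian graph on $n\geq C$ vertices with minimum degree at least $(\log n)^C$ can be decomposed into at most $\frac n2+\frac{Cn}{\log n}$ cycles.
\end{thm}

\begin{thm}\label{thm:EG}
There exists $C>0$ such that any graph on $n\geq C$ vertices with minimum degree at least $(\log n)^C$ can be decomposed into at most $\frac{3n}2+\frac{Cn}{\log n}$ cycles and edges.
\end{thm}

Both leading constants are best possible. For Theorem~\ref{thm:Hajos}, this is shown by complete graphs. For Theorem~\ref{thm:EG}, consider $K_{a,n-a}$, where $a$ is odd and $(\log n)^C\leq a=o(n)$. Each vertex of the larger class meets a single edge of the decomposition, and each cycle has length at most $2a$, so $(\frac32-o(1))n$ cycles and edges are needed (see also \cite{Erdos}).

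Conjecture~\ref{conj:Hajos} itself remains open. Our argument does not remove the error term, and we do not know whether Theorem~\ref{thm:Hajos} holds with error $o(n)$ when the minimum degree tends to infinity arbitrarily slowly.

\subsection{Common neighbourhoods}

Our main result is sensitive to the local structure of the graph. Given a graph $G$ and $x\in V(G)$, define
\[
\kappa_G(x)\coloneqq\max_{y\neq x}\sum_{v\in N_G(x)\cap N_G(y)}\frac1{d_G(v)}
\qquad\text{and}\qquad
\kappa(G)\coloneqq\sum_{x\in V(G)}\kappa_G(x).
\]
Note that
\begin{equation}\label{eq:kappa}
\kappa(G)\leq\sum_{x\in V(G)}\sum_{v\in N_G(x)}\frac1{d_G(v)}\leq|V(G)|.
\end{equation}
We denote by $\odd(G)$ the number of vertices of odd degree in $G$.

\begin{thm}\label{thm:main}
Let $n$ be sufficiently large and let $G$ be a graph on $n$ vertices with $\delta(G)\geq(\log n)^{3000}$. Then, $G$ can be decomposed into at most $\frac{\kappa(G)}2+O(\frac n{\log n})$ cycles and at most $\odd(G)+O(\frac n{\log n})$ edges.
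\end{thm}

We have not optimised the exponent. If $G$ is $d$-regular and any two vertices have at most $\alpha d$ common neighbours, then $\kappa(G)\leq\alpha n$. Thus, Theorem~\ref{thm:main} also shows that small codegrees reduce the number of cycles proportionally.

\begin{proof}[Proof of Theorems \ref{thm:Hajos} and \ref{thm:EG}]
Theorem~\ref{thm:EG} follows from Theorem~\ref{thm:main} and \eqref{eq:kappa}. If $G$ is Eulerian, then the single edges given by Theorem~\ref{thm:main} form an Eulerian graph with $O(\frac n{\log n})$ edges. Decomposing this graph into cycles arbitrarily gives Theorem~\ref{thm:Hajos}.
\end{proof}

\subsection{Path decompositions}

Gallai (see \cite{Lovasz}) conjectured that any connected graph on $n$ vertices can be decomposed into at most $\lceil\frac n2\rceil$ paths. Dean and Kouider \cite{DK} proved that $\frac{2n}3$ paths suffice in any graph. A short argument, independent of the rest of the paper, extends the remaining part of Theorem~\ref{thm:GGKO} to all graphs of large minimum degree.

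\begin{thm}\label{thm:Gallai}
Any graph on $n$ vertices with minimum degree $\delta\geq1$ can be decomposed into at most $\frac n2+O(\delta^{-1/4}n)$ paths.
\end{thm}

\subsection{Organisation}

Section~\ref{sec:overview} outlines the proof of Theorem~\ref{thm:main} and Section~\ref{sec:notation} fixes notation. Theorem~\ref{thm:Gallai} is proved in Section~\ref{sec:paths}. After some preliminaries in Section~\ref{sec:prelim}, we state our three main lemmas in Section~\ref{sec:tools} and deduce Theorem~\ref{thm:main} from them. These lemmas are proved in Sections~\ref{sec:frac}--\ref{sec:absorb}.

\section{Proof overview}\label{sec:overview}

As in the Hamilton decomposition results of \cite{KO,Granet}, we reserve a sparse absorber, decompose almost all of the remaining edges, and finally use the absorber to cover the leftover. The three steps are carried out differently here, since we have neither density nor expansion.

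\subsection{Fractional decompositions}

The core of the proof is a fractional version of Theorem~\ref{thm:main}. By duality, we are given real weights $w$ on the edges of a graph $H$ such that each cycle has weight at most $1$, and we must show that the total weight is at most about $\frac{\kappa(H)}2$.

Suppose first that each \emph{path} has weight at most $1$. Let $F_v(S)$ be the largest weight of a path which starts at $v$ and continues inside a random set $S$. For any edge $uv$, the influence of $u$ on $F_v$ and the influence of $v$ on $F_u$ add up to at least $2w(uv)$. Averaged over the density of $S$, the total influence on each $F_v$ is at most $1$, so the total weight is at most $\frac n2$. This argument was suggested by the use of random vertex orderings in the recent proof of the Erd\H{o}s--S\'os conjecture (see \cite{RS,MV}). To replace $n$ by $\kappa(H)$, we show that the influences on $F_v$ and $F_x$ are almost the same for most edges $vx$.

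To pass from cycles to paths, we split $H$ into parts in which any path can be closed cheaply through a random reservoir of vertices. Such reservoirs are also used in \cite{BM}. The parts are found by propagating minimum labels, in the spirit of the random partitions of Calinescu, Karloff, and Rabani \cite{CKR}.

\subsection{Approximate decomposition}

We remove cycles one at a time, each sampled from a fractional decomposition of the current graph, so that all edges disappear at rate $1$. This is a form of R\"odl's semirandom method \cite{Rodl}. At time $t$, the current graph resembles a random subgraph of $G$ of density $e^{-t}$, so its $\kappa$-parameter is about $e^{-t}\kappa(G)$. Hence, the number of cycles used is about
\[\int_0^\infty \frac{e^{-t}\kappa(G)}2\,dt=\frac{\kappa(G)}2.\]
To keep different edges almost independent, we compute each fractional decomposition inside a fresh random slice of the current graph.

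\subsection{Decomposing the leftovers}

A vertex leaves the process once its degree is polylogarithmic. The absorber joins most vertices to a small set $U$. Using it, we turn the leftover edges into short paths whose endpoints lie in $U$ or in a second small set. We then view these paths as edges on a much smaller vertex set, where a crude bound suffices.

\section{Notation}\label{sec:notation}

All graphs are simple unless stated otherwise. A \emph{decomposition} of a graph is a set of edge-disjoint subgraphs which cover all its edges. We write $G\setminus H$ for the graph obtained from $G$ by deleting the edges of $H$. Given edge weights $w$, we write $w(H)$ for the total weight of $H$. We abbreviate $S\cup\{y\}$ and $S\setminus\{y\}$ to $S+y$ and $S-y$.

From Section~\ref{sec:prelim} onwards, $n$ is sufficiently large and
\[\ell\coloneqq\lceil\log n\rceil,\qquad K\coloneqq\ell^{190},\]
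where logarithms are natural. The constants implicit in $O(\cdot)$ are absolute. A \emph{$t$-random} subset contains each element independently with probability $t$.

A \emph{piece} is a cycle or a single edge. The \emph{cost} of a cycle is $1$ and the cost of a single edge is $\ell$. A \emph{fractional decomposition} of $H$ assigns a number $x_Q\geq0$ to each piece $Q\subseteq H$ so that $\sum_{Q\ni e}x_Q=1$ for all $e\in E(H)$. We denote by $c^*(H)$ the minimum of $\sum_Qx_Q\operatorname{cost}(Q)$ over all fractional decompositions of $H$.

The \emph{core number} $k(v)$ of $v\in V(G)$ is the largest minimum degree of a subgraph of $G$ containing $v$. Note that $k(v)\geq\delta(G)$ and that, for any $a$, each vertex of the subgraph induced by $\{v\mid k(v)\geq a\}$ has degree at least $a$ in it.

\section{Path decompositions: proof of Theorem \ref{thm:Gallai}}\label{sec:paths}

We use the following classical result.

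\begin{thm}[Lov\'asz \cite{Lovasz}]\label{thm:Lovasz}
Any graph on $n$ vertices can be decomposed into at most $\frac n2$ paths and cycles.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:Gallai}]
Start with the decomposition given by Theorem~\ref{thm:Lovasz}. It yields one into at most $n$ paths, so we may assume that $\delta\geq16$. Let $m\coloneqq\lfloor\delta^{1/4}/2\rfloor$. We use two operations.

\emph{Operation 1.} Suppose that the union of the current cycles has a subgraph of minimum degree at least $3m$. In this subgraph, greedily build a path with $m$ edges, all from different cycles. (After $j<m$ steps, at most $j+2j$ edges at the current vertex are forbidden.) Remove its edges from their cycles and add it to the decomposition. This turns $m$ cycles into paths and creates one new path.

\emph{Operation 2.} Suppose that a current path $P$ meets a current cycle $C$, and that no edge of $P$ has both endpoints in $V(C)$. We replace $P$ and $C$ by two paths. Let $v$ be the first vertex of $P$ on $C$ and let $a$ be a neighbour of $v$ on $C$. Let $P_1$ follow $P$ up to $v$ and then follow $C-va$ to $a$. If $a\notin V(P)$, the remaining edges form a second path. Otherwise, the predecessor $a^-$ of $a$ on $P$ lies after $v$ and outside $C$. Extend $P_1$ by $aa^-$. The remaining edges form a path which runs from $a^-$ back along $P$ to $v$, then to $a$, and then along $P$ to its end.

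Apply Operation 1 for as long as possible. The remaining cycles then have fewer than $3mn$ edges in total, so fewer than $\frac{3n}m$ of them are longer than $m^2$. Split each of these into two paths. Now apply both operations for as long as possible.

Suppose that a cycle $C$ remains. Each path which meets $C$ contains an edge inside $V(C)$, so there are at most $\frac{m^4}2$ such paths. Hence, each vertex on a remaining cycle is incident to at least $\delta-m^4\geq3m$ edges of remaining cycles. So Operation 1 applies, a contradiction. Operation 1 was used at most $\frac n{2m}$ times, so we end with at most $\frac n2+\frac n{2m}+\frac{3n}m$ paths.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Long and heavy cycles}

\begin{thm}[Bondy and Fan \cite{BF}]\label{thm:BF}
Let $H$ be a $2$-edge-connected graph on $N\geq3$ vertices with non-negative edge weights $w$. Then, $H$ has a cycle of weight at least $\frac{2w(H)}{N-1}$.
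\end{thm}

The next fact is the observation of Erd\H{o}s and Gallai mentioned in the introduction.

\begin{fact}\label{fact:crude}
Any graph on $N\leq n$ vertices can be decomposed into at most $2\ell N$ pieces.
\end{fact}

\begin{proof}
A graph with $m\geq N$ edges has a subgraph of minimum degree at least $\max\{2,\frac mN\}$, and so a cycle of length at least $\frac mN$. After removing at most $\ell N$ such cycles in turn, fewer than $N$ edges remain.
\end{proof}

\subsection{Probabilistic estimates}

\begin{lm}[{Chernoff--Hoeffding bounds, see \cite[Chapter 2]{JLR}}]\label{lm:Chernoff}
Let $X$ be a sum of $N$ independent indicator variables and let $m\coloneqq\bE[X]$. Then, the following hold.
\begin{enumerate}[\upshape(i)]
\item $\bP[|X-m|\geq\alpha m]\leq2e^{-\alpha^2m/3}$ for $0<\alpha\leq1$.
\item $\bP[X\geq x]\leq e^{-x}$ for $x\geq7m$.
\item $\bP[|X-m|\geq x]\leq2e^{-2x^2/N}$ for $x\geq 0$.
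\end{enumerate}
\end{lm}

Given a real function $F$ on the subsets of a finite set $V$, let $\partial_yF(S)\coloneqq F(S+y)-F(S-y)$. Let $S_t$ be a $t$-random subset of $V$. Since the expectation of $F$ is multilinear in the inclusion probabilities, we have the standard identities
\begin{equation}\label{eq:Russo}
\frac d{dt}\bE[F(S_t)]=\sum_{y\in V}\bE[\partial_yF(S_t)]
\quad\text{and}\quad
\bE[F(S_t)(\mathbf 1_{y\in S_t}-t)]=t(1-t)\bE[\partial_yF(S_t)].
\end{equation}

The subgraphs produced by our random process will satisfy the following weak form of independence.

\begin{definition}[Spread subgraph]
Let $q\colon E(G)\to[0,\infty)$. A random subgraph $\Gamma$ of $G$ is \emph{$q$-spread} if $\bP[E\subseteq E(\Gamma)]\leq\prod_{e\in E}q(e)$ for each set $E$ of at most $3\ell^3$ edges of $G$.
\end{definition}

\begin{lm}\label{lm:tail}
Let $\Gamma$ be $q$-spread and let $\mathcal F$ be a family of non-empty sets of at most three edges, where each $F\in\mathcal F$ has a weight $c_F\in[0,1]$. Let $m\coloneqq\sum_{F\in\mathcal F}c_F\prod_{e\in F}q(e)$. Let $X$ be the largest total weight of a family of disjoint members of $\mathcal F$ contained in $\Gamma$. Then,
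\[\bP[X>(1+\ell^{-1})m+\ell^3]\leq e^{-\ell^2/2}.\]
\end{lm}

\begin{proof}
Let $j\coloneqq\ell^3$. Let $X'$ be the sum of $c_{F_1}\cdots c_{F_j}$ over all sequences of $j$ disjoint members of $\mathcal F$ contained in $\Gamma$. Then, $\bE[X']\leq m^j$, while $X'\geq(X-j)^j$ whenever $X>j$. By Markov's inequality, the probability in question is at most $(1+\ell^{-1})^{-j}\leq e^{-\ell^2/2}$.
\end{proof}

\section{Main tools and proof of Theorem \ref{thm:main}}\label{sec:tools}

\begin{lm}[Fractional decomposition]\label{lm:frac}
Let $H$ be a graph on at most $n$ vertices with $\delta(H)\geq\ell^{180}$. Then, $c^*(H)\leq\frac{\kappa(H)}2+\frac n{\ell^8}$.
\end{lm}

In the next two lemmas, $G$ is a graph on $n$ vertices with $\delta(G)\geq\ell^{2500}$, and for $uv\in E(G)$ we let
\[\lambda(uv)\coloneqq\frac{2K}{\min\{k(u),k(v)\}}.\]
Given $\rho\colon E(G)\to[0,1]$, a \emph{$\rho$-random subgraph} of $G$ contains each edge $e$ independently with probability $\rho(e)$.

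\begin{lm}[Approximate decomposition]\label{lm:approx}
Let $\rho\colon E(G)\to[0,\ell^{-2}]$ and let $R$ be a $\rho$-random subgraph of $G$. Then, there is a random decomposition of $G\setminus R$ into a set $\mathcal Q$ of pieces and a graph $L$ such that the following hold.
\begin{enumerate}[\upshape(i)]
\item The expected total cost of $\mathcal Q$ is at most $\frac{\kappa(G)}2+O(\frac n\ell)$.
\item Conditional on any outcome of $R$, the graph $L$ is $\lambda$-spread.
\end{enumerate}
\end{lm}

\begin{lm}[Absorbing the leftover]\label{lm:absorb}
There exists $\rho\colon E(G)\to[0,\ell^{-2}]$ for which the following holds. Let $R$ be a $\rho$-random subgraph of $G$ and let $L\subseteq G\setminus R$ be a random graph which is $\lambda$-spread conditional on any outcome of $R$. Then, with probability at least $1-\frac1n$, the graph $R\cup L$ can be decomposed into $O(\frac n\ell)$ cycles and at most $\odd(R\cup L)+O(\frac n\ell)$ edges.
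\end{lm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Note that $\delta(G)\geq\ell^{2500}$. Let $\rho$ be given by Lemma~\ref{lm:absorb}, and let $R$, $\mathcal Q$, and $L$ be given by Lemma~\ref{lm:approx}. Conditioning on the conclusion of Lemma~\ref{lm:absorb} multiplies the expected cost of $\mathcal Q$ by at most $(1-\frac1n)^{-1}$. Thus, there is an outcome in which this conclusion holds and $\mathcal Q$ has cost at most $\frac{\kappa(G)}2+O(\frac n\ell)$.

Each single edge costs $\ell$, so \eqref{eq:kappa} implies that $\mathcal Q$ contains $O(\frac n\ell)$ single edges. Removing a cycle does not change the parity of any degree, so $\odd(R\cup L)\leq\odd(G)+O(\frac n\ell)$. Therefore, $\mathcal Q$ and the decomposition of $R\cup L$ together form the required decomposition of $G$.
\end{proof}

\section{Fractional decompositions: proof of Lemma \ref{lm:frac}}\label{sec:frac}

Throughout this section, $H$ is as in Lemma~\ref{lm:frac} and $\eps\coloneqq\ell^{-9}$. By linear programming duality, there exists $w\colon E(H)\to\mathbb R$ such that $w(H)=c^*(H)\geq0$, each cycle has weight at most $1$, and each edge has weight at most $\ell$. We fix such a $w$.

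Consider the subgraph formed by the edges of positive weight. Its bridges have total weight at most $\ell n$ and, by Theorem~\ref{thm:BF}, its other edges have total weight at most $\frac n2$. Since $w(H)\geq0$, it follows that
\begin{equation}\label{eq:apriori}
\sum_{e\colon w(e)<0}|w(e)|\leq\sum_{e\colon w(e)>0}w(e)\leq2\ell n.
\end{equation}

\subsection{Splittings}

We first replace $H$ by a similar graph in which paths, rather than cycles, are light. A few vertices have to be duplicated. For example, a cut vertex may be needed on both sides of its cut.

\begin{definition}[Splitting]
A \emph{splitting} of $H$ consists of a graph $J$, a partition $V(J)=V'\cup V^*$ with $V'\subseteq V(H)$, and a map $\pi\colon V(J)\to V(H)$. We require that $\pi$ fixes each vertex of $V'$, is injective on each component of $J$, and maps the edges of $J$ injectively to edges of $H$. The edges of $J$ inherit their weights from $H$, and the following must hold.
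\begin{enumerate}[\upshape(S1)]
\item $V^*$ is independent in $J$ and $|V^*|\leq\ell^{-10}n$.
\item Each path of $J$ with both endpoints in $V'$ has weight at most $1+\eps$.
\item All but at most $\eps n$ vertices $v\in V'$ satisfy $|N_J(v)\cap V'|\geq(1-\eps)d_H(v)$.
\item $w(H)\leq w(J)+\eps n$.
\end{enumerate}
\end{definition}

\begin{lm}\label{lm:splitexists}
$H$ has a splitting.
\end{lm}

\begin{lm}\label{lm:splitbound}
Any splitting $J$ of $H$ satisfies $w(J)\leq\frac{\kappa(H)}2+O(\eps n)$.
\end{lm}

Lemma~\ref{lm:frac} follows immediately from these two lemmas and (S4).

\subsection{Constructing a splitting}

\begin{proof}[Proof of Lemma \ref{lm:splitexists}]
Let
\[r\coloneqq\ell^{20},\qquad\gamma\coloneqq\ell^{-30},\qquad\eta\coloneqq\ell^{-40},\qquad f\coloneqq\ell^{82},\qquad\zeta\coloneqq\ell^{-175}.\]
Let $H'$ be obtained from $H$ by deleting all edges of weight less than $-\gamma$. By \eqref{eq:apriori}, at most $2\ell^{31}n$ edges are deleted. Unless stated otherwise, neighbours are taken in $H'$.

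\step{1}{Propagating labels}
Independently, choose a $\zeta$-random set $Z\subseteq V(H)$, $\eta$-random sets $W_1,\dots,W_r\subseteq V(H)$, a uniformly random bijection $g_0\colon V(H)\to\{1,\dots,|V(H)|\}$, and a uniformly random $i\in\{1,\dots,r\}$. Let $X\coloneqq Z\cup W_1\cup\dots\cup W_r$.

For $j=1,\dots,r$, obtain the labelling $g_j$ from $g_{j-1}$ by performing the following update twice: simultaneously, each vertex takes the smallest label carried by itself or by one of its neighbours in $Z\cup W_j$. Let $g\coloneqq g_{i-1}$ and call a vertex $v$ \emph{stable} if $g_i(v)=g(v)$.

Condition on $Z,W_1,\dots,W_r$ and fix $v$. Then, $g_j(v)$ is the minimum of $g_0$ over a set $B_j$, where $\{v\}=B_0\subseteq\dots\subseteq B_r$ do not depend on $g_0$. The expected number of $j$ with $g_j(v)\neq g_{j-1}(v)$ is $\sum_j\frac{|B_j\setminus B_{j-1}|}{|B_j|}\leq\log n$. So $v$ is unstable with conditional probability at most $\frac\ell r$.

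If $v$ has a neighbour in $Z$, fix one such neighbour $z(v)$, by a rule depending only on $Z$. Let $V'$ be the set of stable vertices $v\notin X$ for which $z(v)$ is stable or undefined. Each vertex $v$ satisfies
\begin{equation}\label{eq:survive}
\bP[v\notin V']\leq\zeta+r\eta+\frac{2\ell}r\leq3\ell^{-19}.
\end{equation}

\step{2}{Fixing an outcome}
We claim that, with positive probability, all of the following hold.
\begin{enumerate}[(a)]
\item Each stable vertex $v$ has at most $f$ neighbours $y$ with $g(y)<g(v)$.
\item For each stable vertex $z$, the set $E_z$ of edges $yv\in E(H')$ with $v\in N_{H'}(z)$ and $g(y)<g(z)$ contains no matching of size $f$.
\item $|Z|=O(\zeta n)$, and $z(v)$ is undefined for $O(\ell^{-149}n)$ vertices $v$.
\item The edges of positive weight with an endpoint outside $V'$ have total weight $O(\ell^{-18}n)$.
\item Only $O(\ell^{-10}n)$ vertices $v$ satisfy $|N_H(v)\setminus V'|>\frac\eps2d_H(v)$.
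\end{enumerate}
For (a) and (b), condition on $i$, $g_0$, $Z$, and $W_1,\dots,W_{i-1}$, which determine $g$. If $W_i$ contains a neighbour of $v$ with a smaller label, then $v$ is unstable. If $W_i$ contains both endpoints of an edge of $E_z$, then $z$ is unstable, since the update is performed twice. So (a) or (b) fails with probability at most $2n(1-\eta^2)^f\leq2ne^{-\ell^2}$.

At most $8\ell^{-149}n$ vertices have degree less than $\frac12\ell^{180}$ in $H'$, and any other vertex has no neighbour in $Z$ with probability at most $e^{-\ell^5/2}$. Together with \eqref{eq:apriori} and \eqref{eq:survive}, this shows that the four quantities in (c)--(e) have expectations of the stated orders. By Markov's inequality, each exceeds ten times its expectation with probability at most $\frac1{10}$. Thus, we may fix an outcome satisfying (a)--(e).

\step{3}{Defining $J$}
For each stable $z\in Z$, let $Y_z$ consist of the neighbours $y$ of $z$ with $g(y)<g(z)$, together with the vertices of a maximal matching in $E_z$. By (a) and (b), $|Y_z|\leq3f$. Moreover, each edge of $E_z$ meets $Y_z$. Let $D$ be the set of $v\in V'$ which lie in some $Y_z$ or for which $z(v)$ is undefined. By (c), $|D|=O(\ell^{-93}n)$.

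Let $v\in V'\setminus D$ and $z\coloneqq z(v)$. Since $v$ is stable and $z\in Z$, we have $g(v)\leq g(z)$. Since $v\notin Y_z$, we have $g(v)=g(z)$. Hence, any neighbour $y$ of $v$ with $g(y)<g(v)$ satisfies $yv\in E_z$, and so $y\in Y_z$.

Let $V^*$ be the set of pairs $(y,g(z))$, where $z\in Z$ is stable, $y\in Y_z\cap V'$, and $g(y)<g(z)$. We give the pair $(y,a)$ the label $a$ and let $\pi(y,a)\coloneqq y$. The edges of $J$ are defined as follows. Let $yv$ be an edge of $H'[V']$ with $g(y)\leq g(v)$.
\begin{itemize}
\item If $g(y)=g(v)$, join $y$ to $v$.
\item If $g(y)<g(v)$ and $v\notin D$, join $(y,g(v))$ to $v$. (This pair lies in $V^*$ by the previous paragraph.)
\item If $g(y)<g(v)$ and $v\in D$, discard $yv$.
\end{itemize}
All vertices in a component of $J$ have the same label, so $\pi$ is injective on each component. Each edge of $H$ is represented at most once.

\step{4}{Verifying (S1)--(S4)}
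The set $V^*$ is independent and has size at most $3f|Z|=O(\ell^{-93}n)$, so (S1) holds. By (a), at most $f|D|$ edges are discarded, and their total weight is at most $\ell f|D|=O(\ell^{-10}n)$. Together with (d), this gives (S4).

By (a), at most $fn$ edges of $H'[V']$ join vertices with different labels. So at most $2fn$ edges of $H[V']$ are missing from $J[V']$. The number of vertices $v$ incident to more than $\frac\eps2d_H(v)$ of these edges is at most $8fn\eps^{-1}\ell^{-180}=8\ell^{-89}n$. Together with (e), this gives (S3).

Finally, let $P$ be a path of $J$ with distinct endpoints $v,v'\in V'$. Then, $g(v)=g(v')=g_0(u)$ for some vertex $u$. Labels are only passed on by vertices of $X$. So $H'$ contains a walk from $u$ to $v$ of length at most $2r$ in which all vertices but the last lie in $X$, and similarly for $v'$. Since $v\neq v'$, we have $u\in X$. Hence, $H'$ contains a path from $v$ to $v'$ of length between $2$ and $4r$ whose internal vertices lie in $X$. This path has weight at least $-4r\gamma$. As $\pi(P)$ avoids $X$, the two paths form a cycle of $H$. Therefore, $w(P)\leq1+4r\gamma\leq1+\eps$, and (S2) holds.
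\end{proof}

\subsection{Bounding the weight of a splitting}

\begin{proof}[Proof of Lemma \ref{lm:splitbound}]
Define the \emph{value} of a path of $J$ to be its weight if its last vertex lies in $V'$, and its weight minus $\ell$ otherwise. Paths with no edges are allowed. For $v\in V(J)$ and $S\subseteq V(J)$, let $F_v(S)$ be the largest value of a path which starts at $v$ and whose other vertices lie in $S$. Note that $F_v$ is increasing in $S$ and does not depend on whether $v\in S$.

Each edge has weight at most $\ell$ and $V^*$ is independent. So (S2) implies that
\begin{equation}\label{eq:range}
0\leq F_v\leq1+\eps\quad\text{for }v\in V',\qquad\text{and}\qquad-\ell\leq F_v\leq\ell+2\quad\text{for }v\in V^*.
\end{equation}

\step{1}{Bounding weights by influences}
Choose $t$ uniformly from $[\eps,1-\eps]$, and then let $S$ be a $t$-random subset of $V(J)$. Define $I(y,v)\coloneqq\bE[\partial_yF_v(S)]\geq0$ and $I(N,v)\coloneqq\sum_{y\in N}I(y,v)$. Note that $I(v,v)=0$. Integrating the first identity in \eqref{eq:Russo} and using \eqref{eq:range}, we obtain
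\begin{equation}\label{eq:total}
I(V(J),v)\leq1+4\eps\quad\text{for }v\in V',\qquad\text{and}\qquad I(V(J),v)\leq3\ell\quad\text{for }v\in V^*.
\end{equation}

Let $uv\in E(J)$. A path which starts at $u$ and avoids $v$ can be extended backwards by the edge $vu$. Thus,
\begin{equation}\label{eq:extend}
F_v(S+u)\geq w(uv)+F_u(S-v)\qquad\text{and}\qquad F_u(S+v)\geq w(uv)+F_v(S-u).
\end{equation}
Adding these inequalities gives $2w(uv)\leq\partial_uF_v(S)+\partial_vF_u(S)$. Taking expectations and summing over all edges, we get
\begin{equation}\label{eq:wJ}
2w(J)\leq\sum_{v\in V(J)}I(N_J(v),v).
\end{equation}
By monotonicity, \eqref{eq:extend} also implies that $|F_u(S)-F_v(S)|\leq\partial_uF_v(S)+\partial_vF_u(S)-w(uv)$. Let $a(uv)\coloneqq\bE[|F_u(S)-F_v(S)|]$. By \eqref{eq:apriori}, \eqref{eq:total}, and (S1),
\begin{equation}\label{eq:smooth}
\sum_{e\in E(J)}a(e)\leq(1+4\eps)n+3\ell|V^*|+2\ell n\leq3\ell n.
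\end{equation}

\step{2}{Comparing a vertex with its neighbours}
Call $v\in V'$ \emph{good} if it satisfies the inequality in (S3). Let $v$ be good, and let $N\coloneqq N_J(v)$ and $d\coloneqq d_H(v)$. Note that $|N|\leq d$. Let $x\in N\cap V'$ and $\xi\coloneqq|S\cap N|-t|N|$. By the second identity in \eqref{eq:Russo},
\[I(N,v)-I(N,x)=\bE\left[\frac{(F_v(S)-F_x(S))\,\xi}{t(1-t)}\right].\]
We have $t(1-t)\geq\frac\eps2$, $|\xi|\leq n$, and $|F_v-F_x|\leq2$. By Lemma~\ref{lm:Chernoff}(iii), $|\xi|\leq\ell\sqrt d$ with probability at least $1-2e^{-2\ell^2}$. Therefore,
\[I(N,v)\leq I(N,x)+\frac{2\ell\sqrt d}\eps\,a(vx)+\frac1n.\]
There are at least $(1-\eps)d\geq\frac d2$ choices for $x$. Averaging over them gives
\begin{equation}\label{eq:average}
I(N_J(v),v)\leq\frac1{1-\eps}\sum_{x\in N_J(v)\cap V'}\frac{I(N_J(v),x)}{d_H(v)}+\frac{4\ell}{\eps\ell^{90}}\sum_{x\in N_J(v)}a(vx)+\frac1n.
\end{equation}

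\step{3}{Summing}
We sum \eqref{eq:average} over all good $v$. By \eqref{eq:smooth}, the last two terms contribute $O(\ell^{-79}n)$. The first term contributes at most
\[\frac1{1-\eps}\sum_{x\in V'}\ \sum_{y\in V(J)\setminus\{x\}}I(y,x)\sum_{v\in V'\cap N_J(x)\cap N_J(y)}\frac1{d_H(v)}.\]
If the innermost sum is non-empty, then $x$ and $y$ lie in the same component of $J$, so $\pi(y)\neq x$ and this sum is at most $\kappa_H(x)$. By \eqref{eq:total} and \eqref{eq:kappa}, the whole expression is at most $\kappa(H)+O(\eps n)$.

By \eqref{eq:total}, (S1), and (S3), the vertices of $J$ which are not good contribute $O(\eps n)$ to the right-hand side of \eqref{eq:wJ}. Hence, $2w(J)\leq\kappa(H)+O(\eps n)$.
\end{proof}

\section{Approximate decomposition: proof of Lemma \ref{lm:approx}}\label{sec:approx}

\begin{proof}[Proof of Lemma \ref{lm:approx}]
Let $\sigma\coloneqq\ell^{-6}$ and $h\coloneqq n^{-3}$. For $i\geq0$, let
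\[p_i\coloneqq(1-h)^i\qquad\text{and}\qquad V_i\coloneqq\{v\in V(G)\mid p_ik(v)\geq K\}.\]
These sets are deterministic and decreasing, and $d_i(v)\coloneqq d_{G[V_i]}(v)\geq\frac K{p_i}$ for each $v\in V_i$. Let $N$ be the first index with $V_N=\emptyset$. Since $k(v)\leq n$ for all $v$, we have $hN\leq\ell$.

\step{1}{Defining the process}
Let $G_0\coloneqq G\setminus R$. In round $i=0,\dots,N-1$, we proceed as follows. Let $H_i$ be the graph on $V_i$ whose edge set is a $\sigma$-random subset of $E(G_i[V_i])$. Fix a fractional decomposition $(x_Q)$ of $H_i$ of cost $c^*(H_i)$. Select at most one piece, choosing each $Q$ with probability $\frac h\sigma x_Q$. (This is possible since $\sum_Qx_Q\leq n^2$.) Add the selected piece to $\mathcal Q$, and delete its edges from $G_i$ to form $G_{i+1}$. At the end, let $L\coloneqq G_N$.

Given the history before round $i$, the following hold.
\begin{enumerate}[(a)]
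\item Each edge of $G_i[V_i]$ is deleted in round $i$ with probability exactly $h$.
\item Any two given edges are both deleted in round $i$ with probability at most $\sigma^2\cdot\frac h\sigma=\sigma h$.
\end{enumerate}
Moreover, the expected cost of the piece selected in round $i$ is $\frac h\sigma\bE[c^*(H_i)]$.

\step{2}{Spreadness}
Condition on $R$. Let $E$ be a set of $j\leq3\ell^3$ edges of $G$. For each $e\in E$, let $s(e)\leq N$ be such that $e\in E(G[V_i])$ for all $i<s(e)$. Let $m_i$ be the number of $e\in E$ with $s(e)>i$. If these $m_i$ edges all lie in $G_i$, then (a) and (b) imply that at least one of them is deleted in round $i$ with probability at least $m_ih-\binom{m_i}2\sigma h\geq m_ih(1-j\sigma)$. Hence,
\begin{equation}\label{eq:spread}
\bP[e\in E(G_{s(e)})\text{ for all }e\in E]\leq\prod_{e\in E}e^{-hs(e)(1-j\sigma)}\leq\prod_{e\in E}(1+4\ell^{-2})p_{s(e)}.
\end{equation}
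Here we used that $hs(e)j\sigma\leq3\ell^{-2}$ and $e^{-hs(e)}\leq p_{s(e)}e^{h\ell}$.

Taking $s(uv)$ to be the first $i$ for which $uv\notin E(G[V_i])$, we have $p_{s(uv)}<\frac{\lambda(uv)}2$. So \eqref{eq:spread} proves (ii). Taking $s(e)=i$ for all $e$ shows that $H_i$ is a $q_i$-spread subgraph of $G[V_i]$, for the constant function $q_i\coloneqq(1+4\ell^{-2})\sigma p_i$.

\step{3}{Bounding the degrees from below}
Fix $i<N$ and $v\in V_i$. We show that, with probability at least $1-e^{-\ell^2}$,
\begin{equation}\label{eq:degree}
d_{H_i}(v)\geq(1-\ell^{-1})\sigma p_id_i(v).
\end{equation}
For $s\leq i$, let $X_s$ be the degree of $v$ in $G_s[V_i]$. By Lemma~\ref{lm:Chernoff}(ii), $X_0\geq(1-\frac1{3\ell})d_i(v)$ with probability at least $1-e^{-K/(3\ell)}$. Condition on an outcome of $R$ for which this holds.

For $s<i$, the difference $Y\coloneqq X_s-X_{s+1}$ lies in $\{0,1,2\}$ and, by (a), has conditional expectation $hX_s$. For $0<\beta\leq\frac12$, we have $e^{\beta Y}\leq1+\beta(1+2\beta)Y$, and so
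\[\bE[e^{-\beta X_{s+1}}\mid\text{history before round }s]\leq e^{-\beta(1-h-2h\beta)X_s}.\]
Let $\beta\coloneqq\beta_i\coloneqq\frac1{18\ell}$ and, for $s<i$, let $\beta_s\coloneqq\beta_{s+1}(1-h-2h\beta_{s+1})$. Then, $\bE[e^{-\beta X_i}]\leq e^{-\beta_0X_0}$. Since $\beta_s\leq\beta(1-h)^{i-s}$, we have $\sum_{s=1}^ih\beta_s\leq\beta$, and hence
\[\beta_0=\beta p_i\prod_{s=1}^i\left(1-\frac{2h\beta_s}{1-h}\right)\geq\beta p_i(1-3\beta).\]
By Markov's inequality,
\[\bP\left[X_i\leq\left(1-\tfrac1{3\ell}\right)p_iX_0\right]\leq e^{-3\beta^2p_iX_0}\leq e^{-\ell^{187}}.\]
Finally, if $X_i$ is larger than this, then Lemma~\ref{lm:Chernoff}(i) gives $d_{H_i}(v)\geq(1-\frac1{3\ell})\sigma X_i$ with probability at least $1-e^{-\ell^{181}}$. The three estimates together prove \eqref{eq:degree}.

\step{4}{Bounding the cost}
Fix $i<N$ and let $c_v\coloneqq\frac K{p_id_i(v)}\leq1$ for $v\in V_i$. For distinct $x,y\in V_i$, apply Lemma~\ref{lm:tail} to $H_i$ and the paths $xvy$ of $G[V_i]$, where $xvy$ has weight $c_v$. These paths are edge-disjoint. So, with probability at least $1-e^{-\ell^2/2}$,
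\begin{equation}\label{eq:codegree}
\sum_{v\in N_{H_i}(x)\cap N_{H_i}(y)}c_v\leq(1+\ell^{-1})q_i^2\frac K{p_i}\kappa_{G[V_i]}(x)+\ell^3.
\end{equation}
With probability at least $1-n^{-5}$, both \eqref{eq:degree} and \eqref{eq:codegree} hold for all $v,x,y$. In this case, each $v\in V_i$ satisfies $d_{H_i}(v)\geq(1-\ell^{-1})\frac{\sigma K}{c_v}\geq\ell^{180}$, and therefore
\[\kappa(H_i)\leq(1+O(\ell^{-1}))\sigma p_i\kappa(G[V_i])+\frac{2\ell^3n}{\sigma K}.\]
We always have $c^*(H_i)\leq\ell n^2$. So Lemma~\ref{lm:frac} implies that the expected cost of round $i$ is at most
\[h\left((1+O(\ell^{-1}))\frac{p_i\kappa(G[V_i])}2+\frac{2n}{\ell^2}\right).\]
We have $\sum_ihp_i\leq1$ and $hN\leq\ell$. Moreover, $V_i=V(G)$ unless $p_i<\frac K{\delta(G)}$, and the sum of $hp_i$ over the latter indices is at most $\frac K{\delta(G)}\leq\frac1\ell$. Summing over $i$ and using \eqref{eq:kappa}, we obtain (i).
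\end{proof}

\section{Decomposing the leftovers: proof of Lemma \ref{lm:absorb}}\label{sec:absorb}

\begin{proof}[Proof of Lemma \ref{lm:absorb}]
Let $s\coloneqq\ell^{400}$ and $\theta\coloneqq\ell^{-1600}$. Order $V(G)$ by repeatedly removing a vertex of minimum degree, and orient each edge towards its later endpoint. The core number of $v$ is the largest degree at removal among the vertices up to and including $v$. So core numbers are non-decreasing along this order and each $v$ has at most $k(v)$ outedges. Hence, the sum of $\lambda$ over the outedges of any vertex is at most $2K$.

\step{1}{Constructing the absorber}
By Lemma~\ref{lm:Chernoff} applied to an $\ell^{-405}$-random set, there exists $U\subseteq V(G)$ such that $|U|\leq2\ell^{-405}n$ and each vertex has at least $\frac12\ell^{-405}\delta(G)$ neighbours in $U$. Let $Y$ be the set of vertices $v\notin U$ with $\sum_{e\ni v}\lambda(e)>\frac s4$. Then, $|Y|\leq\frac{16Kn}s$. Let $A\coloneqq V(G)\setminus(U\cup Y)$. Define
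\[\rho(au)\coloneqq\frac{2s}{|N_G(a)\cap U|}\]
for each edge $au$ with $a\in A$ and $u\in U$, and let $\rho$ be zero on all other edges.

Let $q\coloneqq\lambda+\rho$ and $d_q(v)\coloneqq\sum_{e\ni v}q(e)$. Since $\delta(G)\geq\ell^{2500}$, we have $q(e)\leq\theta$ for each edge $e$. Moreover, $d_q(a)\leq3s$ for each $a\in A$, and $\sum_vd_q(v)\leq5sn$. Let $R$ and $L$ be as in the statement. Summing over the ways of splitting a set of edges between $R$ and $L$, we see that $R\cup L$ is $q$-spread.

A \emph{link} is a path of length two or three with both endpoints in $U\cup Y$ and all internal vertices in $A$, or a triangle with one vertex in $U$ and two in $A$. In the latter case, we regard the vertex in $U$ as both endpoints. For any $x,y\in U\cup Y$, the sum of $\prod_{e\in E(P)}q(e)$ over the links $P$ with endpoints $x$ and $y$ is at most $\theta d_q(x)+3s\theta d_q(x)$. Let
\[\mu(x)\coloneqq8s\theta d_q(x)+\ell^3.\]
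By Lemmas~\ref{lm:Chernoff} and~\ref{lm:tail}, the following hold with probability at least $1-\frac1n$.
\begin{enumerate}[(a)]
\item Each $a\in A$ satisfies $d_L(a)\leq s\leq d_R(a)\leq3s$.
\item Each vertex has at most $3K$ outedges in $L$.
\item For any $x,y\in U\cup Y$, there are at most $\mu(x)$ edge-disjoint links in $R\cup L$ with endpoints $x$ and $y$.
\end{enumerate}
We now assume (a)--(c) and construct the decomposition.

\step{2}{Forming links}
Set aside, as single edges, the outedges of $L$ at vertices of $U\cup Y$. By (b), there are at most $3K(|U|+|Y|)=O(\frac n\ell)$ of these. Let $L'$ be the rest of $L$, so that each edge of $L'$ starts in $A$.

At each $a\in A$, pair each edge of $L'$ with a distinct edge of $R$. This is possible by (a). Pair the remaining edges of $R$ at $a$ with each other. One edge stays unpaired precisely when $a$ has odd degree in $R\cup L'$, and we then set this edge aside. At most $\odd(R\cup L)+O(\frac n\ell)$ edges are set aside in this way.

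Each edge of $R$ has an endpoint in $U$, so the pairings decompose all remaining edges into links. By (c), at most $\sum_{x\in U}\mu(x)$ of these links are triangles, and we take them as cycles of our decomposition. Each other link either has both endpoints in $U$, or has the form $uay$ with $u\in U$, $y\in Y$, and $ay$ an outedge of $a$ in $L'$.

\step{3}{Combining links into cycles}
We colour these links so that links of the same colour share no internal vertex. By (a), each $a\in A$ lies on at most $2s$ links, so a greedy colouring of the links of the first type uses at most $4s$ colours. By (b), $3K$ further colours suffice for the links of the second type.

Fix a colour and replace each link of this colour by an edge joining its endpoints. This gives a multigraph on $U$ or on $U\cup Y$. Split it into simple graphs, the $j^{\rm th}$ of which consists of the pairs of multiplicity at least $j$. By (c), each vertex $x$ is non-isolated in at most $\mu(x)$ of these graphs. Apply Fact~\ref{fact:crude} to each of them, ignoring isolated vertices. Each resulting cycle corresponds to a cycle of $R\cup L$, since its links are internally disjoint. Each resulting single edge corresponds to at most three edges of $R\cup L$, which we set aside.

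The total number of triangles from Step 2 and pieces from this step is at most
\begin{align*}
(1+8\ell s)\sum_{x\in U}\mu(x)+6\ell K\sum_{x\in U\cup Y}\mu(x)
&=O\left(\ell s^3\theta n+\ell^4s|U|+\ell^4K|Y|\right)\\
&=O\left(\ell^{-399}n+\ell^{-1}n+\ell^{-16}n\right).
\end{align*}
Thus, we have decomposed $R\cup L$ into $O(\frac n\ell)$ cycles and at most $\odd(R\cup L)+O(\frac n\ell)$ edges.
\end{proof}

\end{document}
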